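# Lower bounds for history-based pivot rules

Claude

*Autonomous unpublished manuscript*

**Abstract.** History-based pivot rules for the simplex method give precedence to neglected variables, and thereby escape the classical worst-case examples. We prove that Johnson's least-recently-basic rule, the least-recently-entered rule of Fathi and Tovey, and Zadeh's least-entered rule need exponentially many pivots when ties are broken by smallest index. To our knowledge, no superpolynomial bound on linear programs was known for the first two, while the bounds for Zadeh's rule required a purpose-built tie-breaking rule. We also prove that it is PSPACE-complete to decide whether a given basis is visited, under these three rules and under Cunningham's rule, Bland's rule, the largest-increase rule, and the steepest-edge rule. This confirms a conjecture of Adler, Papadimitriou, and Rubinstein for each of them. All our instances come from Markov decision processes.

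## 1 Introduction

The Klee–Minty cube [15] and its relatives keep some improving variables waiting for exponentially long. Several classical pivot rules prevent this by consulting the history of the run. Zadeh [18] selects the variable that has entered the basis least often. Johnson (see [5]) selects the one that left longest ago, and Fathi and Tovey [11] the one that entered longest ago. Cunningham [5] scans the variables cyclically.

Of these, Cunningham's rule is known to be exponential on linear programs [3]. The lower bounds for Zadeh's rule [6, 7, 13] resolve ties by a procedure designed together with the instance, which leaves open its complexity under a natural tie-breaking rule. For the other two rules, we know of no superpolynomial bound on linear programs.

Adler, Papadimitriou, and Rubinstein [1] proposed a stronger form of lower bound. The *path problem* of a rule asks, given a linear program and two bases, whether the run from the first basis visits the second. They conjectured that this problem is PSPACE-complete for most known rules.

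**Our results.** We build on an idea of Disser, Loho, Maat, and Mosis [8]: view a rule through the rankings of improving variables that it consults, and add gadgets that force these rankings to agree with an order of our choice. Their rankings depend on the current basis and are controlled through the coefficients. A ranking by history must instead be controlled by the run itself. We let the instance produce decoy pivots in a fixed cyclic order, so that a waiting variable never appears neglected.

**Theorem 1.1 (Informal version).** *With ties broken by smallest index, the least-recently-basic, least-recently-entered, least-entered, and least-used-direction rules take $2^{\Omega(N)}$ pivots on linear programs whose feasible regions are combinatorial $N$-cubes.*

The same holds if ties are broken by largest reduced cost (Corollary 5.9). Some assumption on ties is necessary: on a cube, there is a monotone path to an optimum on which no variable enters twice, and suitable ties let these rules follow it.

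The construction can also carry out a computation while it counts. A second construction, which aligns memoryless rankings as in [8], completes the following result.

**Theorem 1.2 (Informal version).** *The path problem is PSPACE-complete for the four rules above, and for Cunningham's rule, Bland's rule, the largest-increase rule, and the steepest-edge rule.*

We do not treat randomized rules or the least-iterations-in-basis rule listed in [2].

**Related work.** Aoshima et al. [2] survey history-based rules. Thomas [17] proved exponential bounds for the rules of Cunningham, Johnson, and Zadeh on acyclic unique sink orientations, which need not arise from linear programs. Our timers descend from the cycle gadgets of [13, 14], and letting entry counts catch up is an idea of [6, 13]. Bounds for classes of memoryless rules appear in [4, 8, 9]. The bound for rules with memory in [8] allows only $o(N/\log N)$ memory states, too few for the history-based rankings of Theorem 1.1.

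The path problem is PSPACE-complete for an artificial rule and polynomial for the shadow vertex rule [1]. For Dantzig's rule, predicting the run was shown to be NP-hard by Disser and Skutella [10] and PSPACE-complete by Fearnley and Savani [12]. From the latter we borrow the plan of driving a computation by an exponential clock.

## 2 Preliminaries

**Markov decision processes** consist of finitely many states and a sink. Each action $a$ available at a state has a reward $\operatorname{rew}(a)$ and leads to state $s$ with probability $P_{a,s}$, and to the sink with the remaining probability. A *policy* picks one action per state. It is *proper* if it reaches the sink almost surely from every state. In that case, $\operatorname{Val}(s)$ is the expected total reward from $s$, and the *value of an action* is $\operatorname{rew}(a)+\sum_sP_{a,s}\operatorname{Val}(s)$.

**The simplex method** is applied to the linear program
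$$\max\sum_a\operatorname{rew}(a)x_a\quad\text{s.t.}\quad\sum_{a\text{ at }s}x_a-\sum_aP_{a,s}x_a=1\ \text{ for all states }s,\qquad x\ge0.$$

**Theorem 2.1 (see [16] and [8, Sec. 2]).** *Suppose this program is feasible and has a finite optimum. Then it is non-degenerate, and its feasible bases are the proper policies. The objective value of a policy is $\sum_s\operatorname{Val}(s)$. The reduced cost of an action at $s$ is its value minus $\operatorname{Val}(s)$. An improving pivot replaces the action at $s$, raises $\operatorname{Val}(s)$ by at least the reduced cost, and lowers no value.*

If there are $N$ states with two actions each and all policies are proper, the feasible region is a combinatorial $N$-cube. A pivot then *flips* a state, and we call a state *improving* if its unused action is.

All rules below need only polynomially many bits of memory. With a non-cycling ratio test, their path problems are in PSPACE by simulation, so we only prove hardness.

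## 3 History-based pivot rules

**Definition 3.1.** Among the improving variables,

- LeastEntered selects one that has entered the basis least often;
- LeastUsedDirection, defined on cubes [2], selects one whose state has flipped least often;
- LeastRecentlyBasic selects one that left the basis longest ago;
- LeastRecentlyEntered selects one that entered the basis longest ago;
- Cunningham selects the first one after the previous entering variable in cyclic index order, starting from index 1.

Events that never happened count as infinitely long ago, and ties go to the smallest index. We call the first two the *counting rules*.

Consider a cube, and fix an order of its states and an initial policy. For Cunningham, we number the variables state by state. For the other rules, we number first the initially nonbasic and then the initially basic variables, each in state order.

**Observation 3.2.** *Each rule flips the first improving state in a ranking of all states.*

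- *The counting rules rank by number of flips, then by state order.*
- *LeastRecentlyBasic ranks by the time of the last flip, and LeastRecentlyEntered by that of the second-last flip. For these two rules, we pretend that the run was preceded by two rounds in which all states flipped in order.*
- *Cunningham ranks cyclically, starting behind the state flipped last.*

*Proof.* After $f$ flips of a state, its nonbasic variable has entered $\lfloor f/2\rfloor$ times. This variable is in the first half of the numbering exactly if $f$ is even. It left the basis at the last flip and entered at the flip before. The two imaginary rounds reproduce the tie-breaking. The claim for Cunningham is immediate. ∎

## 4 Networks of gates and timers

We describe our processes in a language that permits negative coefficients.

**Definition 4.1.** A *network* is a sequence of *units* of two kinds. A *gate* is one state, which is *on* or *off*. A *timer* consists of three states $\mathsf a,\mathsf b,\mathsf c$, each *open* or *closed*, and is *shut* if all three are closed.

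Every unit $u$ has a *gap* $g_u$, an affine function of the outputs of earlier units. Its *output* $y_u$ is $g_u$ if $u$ is on or shut, and $0$ otherwise. Every timer state $x$ also has an *exit value* $e_x$, an affine function of the outputs of all units.

The *pull* on a gate, or on a state of a shut timer, is $g_u$. If a timer has a nonempty set $O$ of open states, the pull on its state $x$ is
$$\frac{3g_u+\sum_{z\in O}e_z}{|O|}-e_x.\tag{1}$$
A state *prefers* to be on or closed if its pull is positive, and off or open if its pull is negative.

**Lemma 4.2.** *Given a network with rational coefficients, one can compute in polynomial time a Markov decision process with the same states, one action per position, and only proper policies, such that in every configuration a state of nonzero pull is improving exactly if it is not in its preferred position.*

*If there are no timers, the on-action of the $u$-th gate exceeds the off-action in value by exactly $\lambda^ug_u$, for a fixed $\lambda\in(0,1)$.*

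*Proof.* Let $N$ be the number of states. Put $B=\frac1{2N}\sum_s\operatorname{Val}(s)$ and $X_s=\operatorname{Val}(s)-B$. Given $\varphi=\alpha_0+\sum_s\alpha_sX_s$ with $\sum_s|\alpha_s|\le\frac1{4N}$, let $A[\varphi]$ be the action with reward $\alpha_0$ that leads to $s$ with probability
$$\alpha_s+\frac{1-\sum_{s'}\alpha_{s'}}{2N}.$$
These probabilities are positive and sum to at most $5/8$. The value of $A[\varphi]$ is $B+\varphi$.

Number the units $1,2,\dots$. Let $M\ge2$ bound the sum of the absolute coefficients, constants included, of every gap and exit value. Put $\lambda=1/(4NM)$ and let $0<\varepsilon\le\lambda^N/2$. Let $Y_u$ be $\lambda^{-u}$ times the mean of $X_s$ over the states of $u$. The actions are as follows.

- A gate has the off-action $A[0]$ and the on-action $A[\lambda^ug_u(Y)]$.
- A timer state $x$ has the open action $A[\varepsilon\lambda^ue_x(Y)]$. Its closed action behaves like $A[\lambda^ug_u(Y)]$ with probability $\varepsilon$, and otherwise moves without reward to a uniformly random state of the same timer.

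All these functions meet the coefficient bound. Every action reaches the sink with positive probability, so all policies are proper.

Fix a configuration. For gates and shut timers, $Y_u$ satisfies the equation that defines $y_u$. This already proves the second claim. In a timer with $k\ge1$ open states, the closed actions have value $B+\lambda^uZ$, where
$$Z=(1-\varepsilon)Y_u+\varepsilon g_u(Y),\qquad 3Y_u=(3-k)Z+\varepsilon\sum_{z\in O}e_z(Y).$$
Hence
$$Z=\varepsilon\cdot\frac{3g_u(Y)+(1-\varepsilon)\sum_{z\in O}e_z(Y)}{k+\varepsilon(3-k)},$$
and $|Y_u|\le4\varepsilon M\max(1,\|Y\|_\infty)$. Induction over the units yields $\|Y-y\|_\infty\le4\varepsilon M^N\max(1,\|Y\|_\infty)$. Since $\|y\|_\infty\le M^N$, we obtain $\|Y-y\|_\infty\le8\varepsilon M^{2N}$.

Now divide the difference of the two action values of a state by $\lambda^u$, or by $\varepsilon\lambda^u$ in a timer that is not shut. The result is the pull, up to an error of $O(\varepsilon M^{2N+1})$. If $D$ is a common denominator of the coefficients, all pulls are multiples of $1/(6D^{N+1})$. So some $\varepsilon$ of polynomial bit length preserves all nonzero signs. ∎

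## 5 Lower bounds for history-based pivot rules

**Theorem 5.1.** *For each rule in Definition 3.1, there are Markov decision processes with $N$ states, two actions per state, and encoding length polynomial in $N$, on which the rule takes $2^{\Omega(N)}$ pivots. Moreover, its path problem is PSPACE-complete.*

The idea is as follows. A timer *fires* when it becomes shut, and the firings drive a counter. The parity of the counter drives a short chain of gates, the *metronome*, which passes on a change one pivot at a time, like the delayer gadget of [8]. The metronome rotates the exit values of the timers. A waiting timer therefore always opens one state before the rule lets it close another, and it fires only when we suppress such an opening. A timer that has been shut falls out of this rhythm, so we keep six copies and retrain each before it is used again.

### 5.1 The construction

Fix $n\ge2$, an alphabet $\Gamma$, a map $F\colon\Gamma^3\to\Gamma$, and a cyclic word $w\in\Gamma^\ell$, possibly empty. Put $w^{(0)}=w$ and $w^{(k+1)}_i=F(w^{(k)}_{i-1},w^{(k)}_i,w^{(k)}_{i+1})$. Let $r=3$ for the counting rules and $r=1$ otherwise. We write $[\,\cdot\,]$ for truth values.

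**Timers.** For every *bank* $\rho\in\mathbb Z_6$, there are

- *counter timers* $(j,\rho,v)$ of *level* $j$, for $0\le j<n$ and $1\le v\le11$;
- *tape timers* $(\rho,i,\omega)$ of level $0$, for every cell $i$ and every $\omega\in\Gamma^3$.

The *clock* is the number of firings of counter timers so far. Let $d_0,\dots,d_{n-1}$ be its digits in base 12, and let $d_n=0$. The *age* of a timer of level $j$ is $(d_{j+1}-\rho)\bmod6$. It advances once every $12^{j+1}$ clock values and determines the *mode*:

| age | 0 | 1 | 2 | 3, 4, 5 |
|---|---|---|---|---|
| counter timer | live | parked | parked | training |
| tape timer | live | live | parked | training |

**Signals.** We represent statements $C$ by affine functions $\langle C\rangle$ of the outputs. Put $D_{j,0}=1$, $D_{j,12}=0$, and $D_{j,v}=\sum_\rho y_{(j,\rho,v)}$ otherwise, where the sum is empty for $j=n$. Let $\langle d_j=v\rangle=D_{j,v}-D_{j,v+1}$. Any other statement about a single digit, such as "$u$ is live", is represented by the corresponding sum. Further, let
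$$\langle\text{cell $i$ of bank $\rho$ reads }\gamma\rangle=[w_i=\gamma]+\sum_\omega\big([F(\omega)=\gamma]-[w_i=\gamma]\big)\,y_{(\rho,i,\omega)}.$$
A timer $u$ of level $j$ has the gap
$$g_u=\langle u\text{ is live}\rangle-10\,\langle u\text{ is training}\rangle-\delta^{j+1},$$
which depends only on level $j+1$. We fix $\delta$ below.

**Triggers.** Each timer has a list of *conditions*.

- For $(j,\rho,v)$: its age is $0$, $d_j=v-1$, and $d_i=11$ for each $i<j$.
- For $(\rho,i,\omega)$: its age is $0$, and cells $i-1,i,i+1$ of bank $\rho-1$ read $\omega_1,\omega_2,\omega_3$, respectively.

Its *trigger* is a gate with gap $1-2\sum_C(1-\langle C\rangle)$, summed over the conditions. We write $s_u$ for the output of the trigger of $u$.

For $1\le t<12^n$, the unique counter timer whose conditions hold at clock $t-1$ is *scheduled for phase $t$*. If $t=12k+1$, then so are the tape timers $(k\bmod6,\,i,\,(w^{(k)}_{i-1},w^{(k)}_i,w^{(k)}_{i+1}))$. A timer $u$ is only scheduled for phases of one parity $\pi_u$. This parity is $v\bmod2$ for $(0,\rho,v)$, it is $0$ for the other counter timers, and it is $1$ for tape timers.

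**Metronome.** Let $\tau=10^{-4}$. A *relay* with input $I$ consists of two gates with gaps $I-1+\tau$ and $I-\tau$, in this order. If their outputs are $y'$ and $y''$, its value is $(y''-y')/(1-2\tau)$. Whatever the input, this is exactly $1$ if both gates are on and $0$ if both are off.

The metronome is a chain of $3r$ relays. The first has input $\langle d_0\text{ is even}\rangle$, and every other takes the value of its predecessor as input. We split the chain into consecutive *groups* $\mathsf a,\mathsf b,\mathsf c$ of $r$ relays. Let $m_x$ be the alternating sum of the values in group $x$, starting with a plus sign.

**Exit values.** The *targets* of a timer $u$ are
$$(\beta_{\mathsf a},\beta_{\mathsf b},\beta_{\mathsf c})=\begin{cases}(m_{\mathsf a},\,1-m_{\mathsf b},\,m_{\mathsf c})&\text{if }\pi_u=0,\\(1-m_{\mathsf a},\,m_{\mathsf b},\,1-m_{\mathsf c})&\text{if }\pi_u=1.\end{cases}$$
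A state *agrees* with target $1$ if it is open, and with target $0$ if it is closed. We set
$$e_{\mathsf a}=100\beta_{\mathsf a}+8,\qquad e_{\mathsf b}=100\beta_{\mathsf b}+4-1000s_u,\qquad e_{\mathsf c}=100\beta_{\mathsf c}+12\beta_{\mathsf a}.$$
We then add $1000\langle u\text{ is parked}\rangle$ to the exit value of the *parking state*, which is $\mathsf b$ if $\pi_u=0$ and $\mathsf a$ otherwise.

Let $L\ge1$ bound the sum of the absolute coefficients of the outputs in every gap and exit value. It does not depend on $\delta$, and we put $\delta=10^{-6}/L$. The units are listed as timers by decreasing level, then triggers, then the metronome.

**State order and start.** The state order is: group $\mathsf a$, all states $\mathsf a$, group $\mathsf b$, all states $\mathsf b$, group $\mathsf c$, all states $\mathsf c$, all triggers. Timers appear by decreasing level in each list. Initially, the metronome gates are off, all timer states agree with their targets, and the triggers are in their preferred positions.

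### 5.2 Due states

We will see that the metronome gates flip in cyclic order. Such a flip is a *beat*, and the *next gate* is the one whose turn it is. *Phase* $t$ begins with the $t$-th flip of the first gate. It is divided into three *windows*, where window $x$ begins with the first beat of group $x$. The *slot* of a window is its part after the last beat of the group. The windows and slots named $x$ belong to the timer states $x$, and those named $\mathsf c$ also belong to the triggers. The run starts at the end of phase $0$.

The *nominal* value of a relay is $1$ if both its gates are on. The nominal output of a trigger is $1$ if it is on, and that of a timer is $1$ if it is shut and live. In all other cases these quantities are $0$. Substitution gives nominal signals, targets, and exit values. Nominal pulls use the gaps $1$, $0$, and $-10$ for live, parked, and training timers. From now on, targets are nominal.

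The nominal $m_x$ alternates $r$ times during window $x$ of phase $t$ and ends at $t\bmod2$. The part of the window after its last change is the *late part*. This is the slot in odd phases, and it begins one beat earlier in even phases. From window to window, the set of states with target $1$ changes as follows:
$$\begin{aligned}t\equiv\pi_u:&\quad\{\mathsf a,\mathsf c\}\to\{\mathsf c\}\to\{\mathsf b,\mathsf c\}\to\{\mathsf b\},\\ t\not\equiv\pi_u:&\quad\{\mathsf b\}\to\{\mathsf a,\mathsf b\}\to\{\mathsf a\}\to\{\mathsf a,\mathsf c\}.\end{aligned}\tag{2}$$
In particular, during window $x$, exactly one of the other two states has target $1$.

A state outside the metronome is *due* if Observation 3.2 ranks it ahead of the next gate.

**Definition 5.2.** An initial segment of the run, within the phases $t<12^n$, is *orderly* if

- (O1) every pivot flips the next gate or a due state;
- (O2) timers fire only in the late part of window $\mathsf c$ of phases for which they are scheduled, and every completed phase contains all its scheduled firings;
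- (O3) no timer is shut while training.

Lemmas 5.3–5.7 concern an arbitrary orderly segment. By (O1), every rule ranks the next gate ahead of the other metronome gates.

The *deficit* of a state is the number of its slots begun since the start of phase 1, minus the number of its flips. We call a state *punctual* at the end of one of its windows if

- for the counting rules, its deficit is zero;
- for LeastRecentlyBasic, its last flip lies in the slot of this window;
- for LeastRecentlyEntered, its last two flips lie in the late parts of this window and of its previous window, one in each.

For Cunningham, every state is punctual. Under every rule, all states are punctual in phase $0$.

**Lemma 5.3.** *Let $x$ be a state outside the metronome.*

*(a) If $x$ is due and remains improving, it stays due until it flips, and it flips before the next beat.*

*(b) Suppose that, when its slot begins, $x$ has not flipped since its previous window ended, and has flipped at most once since the window before that ended. Then $x$ is due. For the counting rules and Cunningham, no assumption is needed. Within the slot, $x$ stays due until it flips or, for Cunningham, a later state flips.*

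*(c) Let $x$ be punctual at the end of a window, and let $W$ be its next window. Until $W$ ends, $x$ is due only in the late part of $W$ and flips at most once. It is due when the slot of $W$ begins, unless it has already flipped. If it flips, it is punctual at the end of $W$.*

*Proof.* By Observation 3.2, $x$ is due exactly if

- for the counting rules, its deficit is positive;
- for LeastRecentlyBasic, it has not flipped since the last flip of the next gate;
- for LeastRecentlyEntered, it has flipped at most once since the second-last flip of the next gate;
- for Cunningham, its slot is running, and neither $x$ nor a later state has flipped in it.

Part (a) follows, since the scan of Cunningham cannot pass an improving state. By (O1), deficits are never negative. During a slot of $x$, the last two flips of the next gate are the beats that ended the previous two windows of $x$. This gives (b).

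For (c), all rules except LeastRecentlyEntered make $x$ due first when the slot of $W$ begins. Under LeastRecentlyEntered, $x$ becomes due exactly two phases after the beat preceding its second-last flip. The late parts of windows two phases apart begin at the same gate. So $x$ becomes due in the late part of $W$, no later than the start of the slot. In every case, one flip ends its being due and restores punctuality. ∎

### 5.3 The life of a timer

**Lemma 5.4.** *(a) A timer has a positive gap if it is live, and a negative gap otherwise.*

*(b) The next gate is improving, except possibly in slot $\mathsf c$ before the scheduled counter timer fires.*

*(c) At the end of each phase, all triggers are in their preferred positions. While a timer is not shut, its trigger is off, with one exception: if the timer is scheduled for phase $t$, its trigger is on from some moment in window $\mathsf c$ of phase $t-1$ until the timer fires.*

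*(d) In a timer that is not shut, all exit values and pulls are within $1/2$ of their nominal values.*

*Proof.* We use induction along the segment and, at each moment, over decreasing levels. Suppose the digit signals of level $j+1$ are nominally correct, and the outputs of that level are within $2\delta^{j+2}$ of nominal. This is trivial for $j+1=n$.

A gap of level $j$ is then within $2L\delta^{j+2}\le\delta^{j+1}/2$ of $1-\delta^{j+1}$, of $-\delta^{j+1}$, or of $-10-\delta^{j+1}$, according to the mode. This gives (a). By (O3), the outputs of level $j$ are within $2\delta^{j+1}$ of nominal. A timer is not shut when it becomes live, and a live shut timer stays shut. So, by (O2), a live timer $(j,\rho,v)$ is shut exactly if $v\le d_j$. The digit signals of level $j$ are therefore nominally correct.

In the same way, every cell signal is nominally $0$ or $1$, and bank $k-1$ reads $w^{(k)}$ while the clock lies in $[12k,12k+11]$. For $k=0$, this holds because an empty bank reads $w$.

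At clock $t-1$, the input of the first relay is within $2L\delta<\tau/2$ of $t\bmod2$. Every later relay has exactly this input when its turn in phase $t$ comes. This gives (b). It also shows that a relay between its two beats has absolute value at most $2\tau$.

The trigger of a counter timer has a positive gap exactly if the timer is scheduled for the phase given by the clock plus one. The trigger of a tape timer has a positive gap exactly if the clock lies in some $[12k,12k+11]$ and the timer is scheduled for phase $12k+1$. All other trigger gaps are negative. So these signs change only when a counter timer fires, once per window $\mathsf c$. Triggers come last in the state order, so by Lemma 5.3(a,b) they flip within the same window. When the gap of a trigger turns negative, its timer is shut and live. This gives (c).

Consequently, the exit values of a timer that is not shut differ from nominal by at most $224\tau+2002L\delta<1/10$. Its gap differs from nominal by at most $2\delta$. Now (d) follows from (1). ∎

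**Lemma 5.5.** *Let $u$ be a timer.*

*(a) Suppose $u$ is live or training and has at most two open states, one of them with target $1$. Suppose also that $\mathsf b$ is closed or the trigger is off. Then every state with target $0$ prefers to be closed. If $u$ is training, every state with target $1$ prefers to be open.*

*(b) Let $u$ be live and $(x',x)\in\{(\mathsf c,\mathsf b),(\mathsf b,\mathsf a),(\mathsf a,\mathsf c)\}$. Suppose that only $x'$ is open and that exactly $x$ and $x'$ have target $1$. If the trigger is off or $x=\mathsf c$, then $x$ prefers to be open.*

*(c) If $u$ is live, its trigger is on, and $\mathsf b$ is closed, then $\mathsf b$ prefers to be closed.*

*(d) If $u$ is parked, its parking state prefers to be open. Once it is open, the other two prefer to be closed.*

*(e) A sole open state prefers to be closed if $u$ is live, and open otherwise.*

*Proof.* We evaluate (1) and apply Lemma 5.4. In (a), the mean nominal exit value of the open states lies in $[50,112]$. A state with target $0$ has nominal pull at least $50-12-30=8$. In training, a state with target $1$ has nominal pull at most $112-100-15=-3$.

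In (b), nominally $e_x-e_{x'}=4$, so the nominal pull is $-1$. In (c), either $u$ is shut with a positive gap, or $e_{\mathsf b}$ is far below the exit values of all open states.

In (d), the gap is negative, and unless $u$ is shut, the parking state has the largest exit value. So its pull is negative. Once it is open, the other states have nominal pull at least $1000/3-112$. In (e), the pull is $3g_u$. ∎

A timer is *in step* at the end of a phase if each of its states agrees with its target and was punctual at the end of its window in this phase. All timers are in step initially.

**Lemma 5.6.** *Let $u$ be in step at the end of phase $t-1$. The following holds in phase $t$ for as long as $u$ is not parked.*

*(a) If $u$ is not scheduled for phase $t$, it never has a sole open state that is due, and it is in step at the end of the phase.*

*(b) If $u$ is scheduled for phase $t$, it can have a sole open state that is due only in the late part of window $\mathsf c$. From the start of slot $\mathsf c$ until $u$ fires, its sole open state is $\mathsf c$, which is due and improving.*

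*Proof.* (a) We go through the three windows. By Lemma 5.3(c), only state $x$ can be due in window $x$, and only in the late part. There it disagrees with its target until it flips. By (2), exactly one of the other states is open, and that state has target $1$. By Lemma 5.4(c), the trigger is off, except possibly in window $\mathsf c$ of a phase $t\not\equiv\pi_u$, when $\mathsf b$ is closed. So Lemma 5.5(a,b) shows that $x$ is improving. By Lemma 5.3, it flips exactly once and is punctual again.

(b) Now $u$ is live, the phase starts with $\mathsf a$ and $\mathsf c$ open, and the trigger is on. State $\mathsf a$ closes as before and is not due again in this phase. State $\mathsf b$ stays closed by Lemma 5.5(c). Thus $\mathsf c$ is the sole open state and is improving by Lemma 5.5(e). Lemma 5.3(a,c) gives the claim. ∎

It remains to bring a used timer back into step.

**Lemma 5.7.** *Let $u$ have level $j$, and put $Q=12^{j+1}$.*

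*(a) Once $u$ has been parked for six full phases, only its parking state is open, and none of its states flips until training begins.*

*(b) In training, the states of $u$ agree with their targets at the end of each phase. Within $2Q$ phases, $u$ is in step.*

*Proof.* (a) By Lemma 5.3(a,b), no state stays improving for three full phases without flipping. Apply this with Lemma 5.5(d), first to the parking state and then to the other two.

(b) A timer that is training initially is covered by Lemma 5.6. Otherwise, training begins when a timer of higher level fires, in the late part of window $\mathsf c$ of an even phase. By then $u$ has been parked for at least eleven full phases. By (a), only its parking state is open, so $\mathsf a$ and $\mathsf b$ agree with their targets.

We claim that in this and every later window $x$ of the training, the other two states stay in agreement, and $x$ agrees at the end. By (2) and Lemma 5.5(a), the other two states are not improving, and $x$ is improving exactly while it disagrees. So it suffices to show that $x$ is due if it disagrees in its slot.

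*Case $r=1$.* The target of $x$ changes once per window. Hence $x$ flips only in late parts of its windows, at most once in each, and by (a) it did not flip in the two phases before training. So Lemma 5.3(b) applies. For Cunningham, it also applies to the very first window, because the firing timer precedes $u$ in the state order. This proves the claim. Every state thus flips exactly once in each of its full windows, in the late part. The third full phase is odd, so its late parts are slots, and $u$ is in step at its end.

*Case $r=3$.* Initially $x$ agreed with its target, which changes three times per window. So, during a slot, $x$ agrees exactly if its deficit is even. A disagreeing state therefore has a positive deficit and is due, which proves the claim.

Each full window of $x$ now starts with an even deficit. If it is zero, $x$ flips once and it stays zero. If it is at least two, $x$ follows the first two changes of its target before the respective next beat, and follows the third by the end of the slot. The deficit then drops by two.

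By induction over the cycles of $u$ and Lemma 5.6, the timer was in step just before its age last became $0$, or else at the start of the run. So training begins with deficits at most $3Q+1$, and $2Q$ phases suffice. ∎

### 5.4 Completing the proof

**Lemma 5.8.** *The run is orderly until the end of phase $12^n-1$, and it reaches this point.*

*Proof.* Consider an orderly segment. Training lasts $3Q$ phases. So, by Lemmas 5.6 and 5.7, Lemma 5.6 applies to every live timer that is not shut.

By Lemmas 5.4(b) and 5.6(b), the next gate or some due state is improving. Hence there is another pivot, and it satisfies (O1).

If this pivot is a firing, the timer is live by Lemma 5.5(e). By Lemma 5.6, it is scheduled for the current phase, and we are in the late part of window $\mathsf c$. If the pivot begins a new phase, no due state is improving, so all scheduled timers have fired by Lemma 5.6(b). This gives (O2).

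A timer is not shut when its training begins, by Lemma 5.7(a), and it cannot fire in training. This gives (O3). Since the run is finite, it must pass through all the phases. ∎

*Proof of Theorem 5.1.* For the empty word, the network has $N=264n+6r$ states, and the run has at least $12^n-1$ pivots. Lemma 4.2 supplies the process.

For hardness, encode a linear bounded automaton with a PSPACE-complete language by $F$, and its input by $w$, such that a symbol $\star$ appears in some $w^{(k)}$ exactly if the input is accepted. Let $F$ return $\star$ whenever one of its arguments is $\star$. Choose $n=O(\ell)$ with $12^{n-2}\ge|\Gamma|^\ell+\ell+2$. On an accepted input, $w^{(k)}=\star^\ell$ for all $k\ge12^{n-2}-2$.

Under this assumption, we can compute the basis $B^*$ at the end of phase $12^{n-1}-1$ in polynomial time:

- The metronome gates are on, and the triggers are in their preferred positions.
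- The shut timers are the live counter timers with $v\le d_j$ and the live tape timers with $\omega=(\star,\star,\star)$.
- Parked timers have only their parking state open, and all remaining timers agree with their targets.

So $B^*$ is visited if the input is accepted. Otherwise, no tape timer with $\omega=(\star,\star,\star)$ fires up to the end of phase $12^{n-1}$. In that phase, the timer $(n-1,0,1)$ fires. Its gap is a positive constant, so it stays shut forever, whereas it is not shut in $B^*$. Hence $B^*$ is never visited. ∎

**Corollary 5.9.** *The lower bound and the hardness also hold on linear programs if ties are broken by largest reduced cost.*

*Proof.* Let $K$, of polynomial bit length, exceed the ratio of any two positive reduced costs. Multiply the $i$-th column and objective coefficient by $K^{-i}$. This preserves the feasible bases and the improving variables, and it makes the ranking by reduced cost agree with the ranking by index. ∎

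**Question 5.10.** Is Zadeh's rule exponential when ties are broken uniformly at random?

## 6 Hardness for memoryless ranking-based rules

Bland selects the improving variable of smallest index. LargestIncrease maximizes the *gain*, that is, the increase in objective value. SteepestEdge maximizes the gain divided by the Euclidean length of the edge.

**Theorem 6.1.** *The path problem is PSPACE-complete for Bland, LargestIncrease, and SteepestEdge. The same reduction works for all three, however ties are broken.*

We divide the pivots of a process into ordered classes and show that every run respecting this order evaluates a quantified formula. Then, as in [8], we make the three rankings agree on the classes.

Given a Boolean circuit $f_0(x_1,\dots,x_n)$, put
$$f_i(x_{i+1},\dots,x_n)=\neg f_{i-1}(0,x_{i+1},\dots,x_n)\vee\neg f_{i-1}(1,x_{i+1},\dots,x_n).$$
For even $n$, we have $f_n=\exists x_n\forall x_{n-1}\cdots\forall x_1\,f_0$, so computing $f_n$ is PSPACE-hard.

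**The network.** We use only gates, and call a gate *correct* if it is in its preferred position. Let $h=\lceil\log_2(n+2)\rceil$.

First come the *counter gates* $h+n,\dots,1$, with $g_{h+n}=1$ and $g_{k-1}=2y_k-g_k$. They form a Klee–Minty cube. All their gaps are $\pm1$, and the *bit* $(1+2y_k-g_k)/2$ indicates whether gate $k$ is correct. Flipping gate $k$ toggles bits $1,\dots,k$. We read the lowest $h$ bits as a number $s$ and the others as $x_1,\dots,x_n$.

For $0\le i\le n$, *latch* $i$ is a gate with gap $\sigma_i-\eta_i$, where $\eta_i=16^{-(h+i)}/4$. For $i<n$, it is followed by a *reader* with gap $-1-2y/\eta_i$, where $y$ is the output of the latch. Denote the output of the reader by $R_i$. If $\sigma_i\in\{0,1\}$ and the reader is correct, then $R_i=[\text{latch $i$ is on and }\sigma_i=0]$.

The signals
$$\sigma_0=[s=0]\wedge f_0(x),\qquad\sigma_i=[s=i]\wedge x_1\wedge\dots\wedge x_{i-1}\wedge\neg R_{i-1}$$
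are computed by NOR circuits placed just before their latches. A NOR of $\alpha$ and $\alpha'$ is a gate with gap $1-2\alpha-2\alpha'$. Readers and NOR gates are *logic gates*.

**Locks.** Apply Lemma 4.2, and modify every state $u$ by the following gadget from [8, 9]. Its two actions $A_0,A_1$ are replaced by moves without reward to new states $u_0,u_1$. State $u_i$ has two actions. It can *return* to $u$ without reward, or it can *pass*, which behaves like $A_i$ with probability $p_u$ and returns otherwise.

A policy is proper exactly if each chosen $u_i$ passes. The old states then keep their values. The only cycles that avoid the sink have reward zero, so Theorem 2.1 applies.

Call $u$ *locked* if the helper state not chosen returns, and *loose* if it passes. Let $\Delta=\pm\lambda^ug_u$ be the reduced cost of the unused original action. The helper not chosen has value $\operatorname{Val}(u)$ if $u$ is locked, and $\operatorname{Val}(u)+p_u\Delta$ if $u$ is loose. So there is no improving pivot at $u$ or its helpers if $g_u=0$, and otherwise the improving pivots are:

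| pivot | available if $u$ is | effect | gain |
|---|---|---|---|
| unlock | incorrect and locked | $u$ becomes loose | $p_u\lambda^u\lvert g_u\rvert$ |
| turn | incorrect and loose | $u$ flips and stays loose | at least $\lambda^u\lvert g_u\rvert$ |
| lock | correct and loose | $u$ becomes locked | $p_u\lambda^u\lvert g_u\rvert$ |

Initially, all bits are $0$, all latches are off, and all gates are locked.

**Classes.** The first class consists of all turns and all pivots of logic gates. The second consists of the locks and unlocks of latches with positive gap. The locks and unlocks of the counter gates $1,2,\dots,h+n$ follow, one class per gate. Directly after the class of counter gate $h+i$, we insert the locks and unlocks of latch $i$ with negative gap. A run is *obedient* if it always pivots in the earliest available class.

Let $B^*$ be the basis in which all gates are locked, latch $n$ is on, and all other gates are correct. It can be computed gate by gate.

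**Lemma 6.2.** *An obedient run visits $B^*$ if and only if $f_n$ is true.*

*Proof.* Call a basis *calm* if the first class is empty. By induction over the gates, the logic gates at a calm basis are correct and all $\sigma_i$ are Boolean. Every loose gate is then correct as well. Counter gates and latches are locked and unlocked only at calm bases.

A counter gate is unlocked only when all lower ones are correct and locked, and its turn follows immediately. It becomes incorrect again only through the turn of a higher gate, at which time it is locked. So the bits count through $0,1,\dots,2^{h+n}-1$.

We observe latch $i$ at calm bases.

- If it has just changed from off to on, it is loose and hence correct, so $\sigma_i=1$.
- If $\sigma_i=1$, the first two classes bring it to on and locked before any later class is served. The signal $\sigma_i$ persists meanwhile, because the gates before the latch do not move.
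- Once on and locked, it stays so until the lowest $h+i$ bits are all $1$, since until then an earlier class is available. At that point $s>n$ and $\sigma_i=0$, so it is unlocked and turned off before the counter advances.

Thus, within each stretch of fixed $x_{i+1},\dots,x_n$, the latch records whether $\sigma_i=1$ has occurred.

By induction on $i$, latch $i$ holds $f_i(x_{i+1},\dots,x_n)$ after the step with $s=i$ and $x_1=\dots=x_i=1$. This is clear for $i=0$. For $i>0$, the stretch contains two steps at which $\sigma_i$ can be $1$, one for each value of $x_i$. At these steps, $\sigma_i=\neg f_{i-1}(x_i,\dots,x_n)$.

If $f_n$ is false, latch $n$ is therefore never on and locked. If $f_n$ is true, it becomes on and locked. Its unlock lies in the last class, so the run reaches the basis at which no other pivot is improving, which is $B^*$. ∎

**Lemma 6.3.** *For suitable probabilities $p_u$, indices, and column scaling, all computable in polynomial time, the runs of all three rules are obedient.*

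*Proof.* Each variable can be improving in only one class. For a latch, passing at the on-helper and returning at the off-helper require a positive gap, and the other two helper actions require a negative gap. Numbering the variables class by class makes Bland obedient.

Let $N$ be the number of gates. Choose $G\ge1$, of polynomial bit length, such that all nonzero gaps in all configurations have absolute value in $[1/G,G]$. Put $p=\lambda^N/(8G^2)$ and $p_u=p\,\theta_u/\lambda^u\le1/2$, where
$$\theta_u=\begin{cases}4G^2&\text{for logic gates,}\\1&\text{for latches,}\\16^{-k}&\text{for counter gate }k.\end{cases}$$
Pivots of the first class gain at least $4pG$, and all others gain at most $pG$. At a calm basis, a pivot of the second class gains at least $p/2$. Counter gate $k$ gains $16^{-k}p$, and latch $i$ with negative gap gains $16^{-(h+i)}p/4$. So every pivot of the earliest available class gains at least four times as much as any pivot of a later class. Hence LargestIncrease is obedient.

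At every vertex, the variable of a return action is $1$ if it is basic, since no used action leads to its state, and $0$ otherwise. Locks and unlocks thus change exactly one return variable, by $1$, and turns change none. All vertex coordinates have polynomial bit length. So we can rescale the remaining variables until their joint change along any edge has norm at most $1$. Then locks and unlocks have length in $[1,2]$, and turns have length at most $1$. The factor of four makes SteepestEdge obedient. The rescaling does not affect the other two rules. ∎

Lemmas 6.2 and 6.3 prove Theorem 6.1. Together with Theorem 5.1, this gives Theorem 1.2.
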